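\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{(\!(#1,#2)\!)}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\sC}{\mathsf C}
\newcommand{\fin}{f_{\mathrm{in}}}
\newcommand{\fbg}{f_{\mathrm{bg}}}
\newcommand{\Div}{\operatorname{div}}
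\newcommand{\tr}{\operatorname{tr}}
\let\pa\partial
\let\na\nabla
\let\vp\varphi
\let\les\lesssim

\title[Landau implosion from compactly supported data]{Implosion at prescribed points from compactly supported data in the Landau equation with very hard potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that implosion in the three-dimensional inhomogeneous Landau equation is a local phenomenon. For $\gamma\in(\sqrt3,4)$, any uniformly smooth nonnegative datum with Gaussian decay in velocity, vacuum included, can be modified near finitely many prescribed points so that the solution implodes simultaneously at these points and stays $C^\infty$ everywhere else. In particular, blowup occurs from data in $C_c^\infty(\R^6)$ with arbitrarily small mass, energy and amplitude. For $\gamma\ge4$ the construction works when the background density is bounded below. No symmetry is assumed, and the rate of convergence to the imploding local Maxwellian is optimal up to the endpoint. This strengthens a theorem of Bedrossian, Chen, Gualdani, Ji, Vicol and Yang, which concerns rotation-invariant solutions of infinite mass and $\gamma\in(\sqrt3,2]$. The threshold $\sqrt3$ is not lowered.
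\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the spatially inhomogeneous Landau equation
\begin{equation}\label{eq:L}
\pa_tf+v\cdot\na_xf=Q(f,f),\qquad x\in\Omega,\quad v\in\R^3,
\end{equation}
where $f\ge0$ and $\Omega$ is $\R^3$ or $\mathbb T^3$. With $\Phi(z)=|z|^\gamma(|z|^2I-z\otimes z)$, the collision operator is
\begin{equation}\label{eq:Q}
\begin{gathered}
Q(f,g)=\Div_v\big(A[f]\na_vg-\mathsf b[f]g\big)=A[f]:\na_v^2g+\mathsf c[f]g,\\
A[f]=\Phi*f,\qquad \mathsf b[f]=-2(|z|^\gamma z)*f,\qquad \mathsf c[f]=2(\gamma+3)|z|^\gamma*f .
\end{gathered}
\end{equation}
A positive constant in front of $Q$ can be absorbed into $f$. Our results therefore hold for every Knudsen number.

Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} proved that \eqref{eq:L} has singular solutions for $\gamma\in(\sqrt3,2]$, by lifting a smooth implosion of the compressible Euler equations. Their solutions are rotation invariant, are close to a local Maxwellian at every point of $\R^3$, and have infinite mass and energy. This leaves open whether a finite amount of gas can form a singularity. For the Euler equations one would localize by finite speed of propagation. That tool is not available for \eqref{eq:L}, and a datum with vacuum lies outside every perturbative regime around a Maxwellian. We show that the implosion can nevertheless be inserted into an arbitrary smooth background.

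\subsection{Main result}
Fix $\gamma>\sqrt3$. By \cite{SWWZ}, the monatomic Euler equations have a smooth imploding profile with blowup speed $r\in\big(\frac{\gamma+3}{\gamma+2},3-\sqrt3\big)$. Let $U$ be its velocity and $\Sigma$ the square root of its temperature; see Section~\ref{sec:profile}. Put
\[
\lambda=1/r,\qquad \beta_*=(\gamma+2)(r-1)-1>0,\qquad \mu(\xi)=(2\pi)^{-3/2}e^{-|\xi|^2/2}.
\]
The local Maxwellian that implodes at the origin at time $T$ is
\[
\cM(t,x,v)=\mu\Big(\frac{(T-t)^{1-\lambda}v-U(X)}{\Sigma(X)}\Big),\qquad X=\frac{x}{(T-t)^\lambda}.
\]
Let $p=(\gamma+2)/3$ if $\gamma<4$ and $p=1$ if $\gamma\ge4$, so that $1\le p<2$. Let $\cG$ be the Fr\'echet space of smooth functions $g(x,v)$ such that $e^{d\ang v^p}\na_{x,v}^ng$ is bounded for all $d$ and $n$. It contains $C_c^\infty$ and the constant Maxwellians. We write $(\varrho,\mathsf m,\mathsf e)=\int f\,(1,v,|v|^2)\,dv$.

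\begin{theorem}\label{thm:main}
Let $\gamma>\sqrt3$, $\alpha>0$ and $0<\beta<\beta_*$. Let $Z\subset\Omega$ be finite and nonempty, and let $0\le\fbg\in\cG$. If $\gamma\ge4$, assume also that $\inf_x\int\fbg\,dv>0$.

For every sufficiently small $\delta>0$ and every $T\in(0,T_0(\delta))$ there is a datum $0\le\fin\in\cG$, equal to $\fbg$ where $\operatorname{dist}(x,Z)\ge5\delta$, for which \eqref{eq:L} has a unique nonnegative solution $f\in C([0,T);\cG)$. It has the following properties, for every $y\in Z$.
\begin{enumerate}[\upshape(a)]
\item Data: $\fin\le\fbg+2\alpha\cM(0,x-y,v)$ for $|x-y|\le5\delta$. One can take $\fin$ compactly supported if $\fbg$ is, and strictly positive if $\fbg$ is.
\item Regularity: $f$ is bounded, and it extends to a $C^\infty$ function on $[0,T]\times\Omega\times\R^3$ minus $\{T\}\times Z\times\R^3$. For each $v$ and each $\vartheta\in(0,1]$, the $C^\vartheta$ seminorm of $f(t,\cdot,v)$ on $\{|x-y|\le(T-t)^\lambda\}$ is at least $c(T-t)^{-\lambda\vartheta}$ for $t$ near $T$.
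\item Hydrodynamic limit: for $0\le t<T$, $|x|\le\delta$ and $v\in\R^3$,
\begin{equation}\label{eq:rate}
|f(t,y+x,v)-\alpha\cM(t,x,v)|\le C\big(|x|+(T-t)^\lambda\big)^\beta\,\cM(t,x,v)^{1/2}.
\end{equation}
\item Implosion: as $\tau=T-t\to0$, locally uniformly in $X$,
\[
\big(\tau^{3(1-\lambda)}\varrho,\ \tau^{4(1-\lambda)}\mathsf m,\ \tau^{5(1-\lambda)}\mathsf e\big)(t,y+\tau^\lambda X)\to\alpha\Sigma^3\,\big(1,\ U,\ 3\Sigma^2+|U|^2\big)(X).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\sqrt3<\gamma<4$, $\eta>0$ and $0\le f_0\in C_c^\infty(\R^6)$, for instance $f_0=0$. There is $0\le\fin\in C_c^\infty(\R^6)$ with
\[
\|\fin-f_0\|_{L^\infty}+\iint\ang v^2|\fin-f_0|\,dx\,dv<\eta
\]
whose solution is a Schwartz function of $(x,v)$ before some time $T<\eta$ and implodes at time $T$ as in Theorem~\ref{thm:main}.
\end{corollary}

\begin{remark}[Comparison with \cite{BCGJVY}]
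Take $Z=\{0\}$, a constant Maxwellian as $\fbg$, and positive $\fin$. Then $f(Tt,T^\lambda x,T^{\lambda-1}v)$ blows up at time $1$ and solves the equation with the small Knudsen number $T^{\lambda\beta_*}$. This is the setting of \cite[Theorem 1.1]{BCGJVY}, and conclusions (a)--(c) of that theorem follow from (b)--(d) above. The main gain is that the background is arbitrary: it may vanish, be far from equilibrium, and have no symmetry. In addition, the singular set is any finite set, $\gamma$ may exceed $2$, and one solution has all its derivatives bounded away from the singular set. In \cite{BCGJVY} a fixed finite number of derivatives is controlled.
\end{remark}

\begin{remark}[Rate of convergence]\label{rem:rate}
The effective Knudsen number in the core is proportional to $(T-t)^{\lambda\beta_*}$. The bound in \cite{BCGJVY} on the full perturbation is its power $\frac12-10^{-4}$, while \eqref{eq:rate} gives any prescribed power below $1$. No solution satisfies \eqref{eq:rate} with $\beta>\beta_*$; see Section~\ref{sec:end}. The estimate also shows that the error at time $T$ tends to zero as $x\to y$. It was previously only known to be small.
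\end{remark}

\begin{remark}[Range of $\gamma$]
One would most like to have Corollary~\ref{cor} for $\gamma\le\sqrt3$, and we do not obtain this. The proof uses the lower bound only through $\gamma>1$ and $\beta_*>0$, but the second condition fails for the profiles of \cite{SWWZ} when $\gamma\le\sqrt3$. See \cite{GHS} for obstructions in that range. The restriction $\gamma<4$ in the presence of vacuum comes only from Lemma~\ref{lem:lin}.
\end{remark}

\subsection{Related work}

\subsubsection{Well-posedness for the Landau equation}
Guo \cite{Guo} constructed global solutions near a Maxwellian, and we use his coercivity estimate. For large data, local existence with $\gamma\in[0,1]$ is due to Chaturvedi \cite{Cha1} and, for rough data, to Snelson and Taylor \cite{ST}. Vacuum is stable in weighted Sobolev norms for $\gamma\in(-2,1)$ by \cite{Luk,Cha2}. The local theory in \cite{BCGJVY} is restricted to a neighborhood of a local Maxwellian, so we prove the large-data statement that we need in Section~\ref{sec:lwp}.

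\subsubsection{Implosion for compressible fluids}
Smooth implosions were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, and extended to all adiabatic exponents in \cite{BCG}. The monatomic profiles with $r$ close to $3-\sqrt3$ are due to Shao, Wang, Wei and Zhang \cite{SWWZ}. Cao-Labora, G\'omez-Serrano, Shi and Staffilani \cite{CGSS} removed the radial symmetry by means of an angular repulsivity condition. They also observed that a fluid can implode at several points. Our treatment of the linearized Euler equations follows these works and the weighted estimates of \cite{CCSV}.

\subsubsection{Kinetic singularities}
The result of \cite{BCGJVY} has been carried over to the Boltzmann equation with $\gamma\in(\sqrt3,2]$, with angular cutoff in \cite{JSWZZ} and without it in \cite{CGJSY}. Those solutions are again rotation invariant and have infinite mass; the ones in \cite{JSWZZ} have finite relative entropy. The homoenergetic singular solutions of \cite{CGN} have spatially constant density. We know of no earlier singular solution of \eqref{eq:L} with compactly supported data.

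\subsection*{Organization}
Section~\ref{sec:setup} sets up the problem and outlines the argument. Sections~\ref{sec:macro} and~\ref{sec:coll} treat the linearized Euler operator and the collision operator. Section~\ref{sec:energy} combines them in a localized energy estimate. Section~\ref{sec:constr} proves Theorem~\ref{thm:main}. The local theory in Section~\ref{sec:lwp} is independent of the rest of the paper.

\section{Self-similar variables and outline of the proof}\label{sec:setup}

\subsection{The Euler profile}\label{sec:profile}
We use \cite[Theorem 1.1]{SWWZ} in the following form, with $U=\mathbf U_E/r$ and $\Sigma=S_E/(r\sqrt{15})$ in the notation of that paper. For a sequence of exponents $r<3-\sqrt3$ tending to $3-\sqrt3$, there are a smooth radial vector field $U$ and a smooth radial function $\Sigma$ such that
\begin{equation}\label{eq:prof}
\begin{aligned}
(1-\lambda)U+(\lambda X+U)\cdot\na U+5\Sigma\na\Sigma&=0,\\
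(1-\lambda)\Sigma+(\lambda X+U)\cdot\na\Sigma+\tfrac13\Sigma\Div U&=0,
\end{aligned}
\end{equation}
\begin{equation}\label{eq:decay}
\Sigma\asymp\ang X^{1-r},\qquad|\na^n(U,\Sigma)|\les_n\ang X^{1-r-n}.
\end{equation}
Moreover, with the sound speed $\sC=\sqrt{5/3}\,\Sigma$ and some $c_0>0$,
\begin{equation}\label{eq:rep}
\lambda+\Lambda(X)\ge c_0,\qquad \Lambda:=\min_{|e|=1}e\cdot(\na U)e-|\na\sC|.
\end{equation}
Condition \eqref{eq:rep} combines the radial and the angular repulsivity inequalities of \cite{SWWZ}.

Let $C_1$ bound both $|U|+\sC$ and $\ang X|\Lambda|$. Set $R=(1+2C_1)/c_0$ and $\vp=R+\ang X$. Then
\begin{equation}\label{eq:R}
\lambda R-|U|-\sC+\vp\Lambda\ge c_0R-2C_1=1.
\end{equation}

\subsection{The equation near a singular point}
Fix $y\in Z$. Write $\tau=T-t=e^{-s}$, $s_0=-\log T$, and
\[
x=y+\tau^\lambda X,\qquad v=\tau^{\lambda-1}\big(U(X)+\Sigma(X)\xi\big),\qquad f(t,x,v)=\alpha F(s,X,\xi).
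\]
The normalized velocity $\xi$ is that of \cite{BCGJVY}. As in \cite{JSWZZ}, we use it as an independent variable. By \eqref{eq:prof}, equation \eqref{eq:L} becomes
\begin{equation}\label{eq:F}
(\pa_s+\lambda X\cdot\na_X+\cT)F=\nu Q(F,F),
\end{equation}
where $\nu=\alpha e^{\lambda\beta_*s}\Sigma^{\gamma+3}$ and
\[
\cT=(U+\Sigma\xi)\cdot\na_X+\mathsf B\cdot\na_\xi,\qquad
\mathsf B=5\na\Sigma-\xi\cdot\na U+\tfrac13(\Div U)\xi-(\xi\cdot\na\Sigma)\xi .
\]
The local length scale is $\ell=e^{-\lambda s}\vp\asymp|x-y|+\tau^\lambda$. Since $(r-1)(\gamma+3)=r+\beta_*$,
\begin{equation}\label{eq:nu}
\nu\asymp\vp^{-r}\ell^{-\beta_*},\qquad|\na^n\nu|\les_n\nu\vp^{-n}.
\end{equation}
We always take $s$ so large that $e^{-\lambda s}\le\delta$. Then $\ell\les\delta$ on $\{|x-y|\le4\delta\}$.

\subsection{Decomposition of the perturbation}\label{sec:decomp}
Let $(g,g')=\int gg'\mu^{-1}d\xi$. Let $P$ be the orthogonal projection onto the span of $\mu$, $\xi_i\mu$, $|\xi|^2\mu$, and put $g^\perp=g-Pg$. We call $g$ macroscopic if $g=Pg$ and microscopic if $Pg=0$. Let $\cL g=Q(\mu,g)+Q(g,\mu)$. The perturbation $h=F-\mu$ solves
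\begin{equation}\label{eq:h}
(\pa_s+\lambda X\cdot\na_X+\cT)h=\nu\cL h+\nu Q(h,h)+S,
\end{equation}
with the microscopic source
\[
S=(\mathsf B\cdot\xi)\mu=-\Big[(|\xi|^2-5)\,\xi\cdot\na\Sigma+\big(\xi\otimes\xi-\tfrac13|\xi|^2I\big):\na U\Big]\mu .
\]
Let $h_1$ be the microscopic solution of $\nu\cL h_1=-S$, constructed in Lemma~\ref{lem:corr}. It is the first Chapman--Enskog correction; compare \cite{Caf}.

Given an integer $k$, put $q=2(k+1)/(\gamma-1)$. Let $\Psi_0\ge0$ be smooth on the open ball $B_3$, equal to $0$ on $B_2$, and equal to $(3-|x|)^{-q}$ near $\pa B_3$. Let $\Psi=\Psi_0((x-y)/\delta)$. Let $\chi=e^{-\Psi}$, extended by zero to $|x-y|\ge3\delta$. Then $|\na_X^n\chi|\les\vp^{-n}$, and
\begin{equation}\label{eq:Psi}
|\na_X^n\Psi|\les\vp^{-n}(1+\Psi)^{(\gamma+1)/2},\qquad1\le n\le k+1 .
\end{equation}
Our unknown is $H=\chi(h-h_1)$. It solves
\begin{equation}\label{eq:H}
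(\pa_s+\lambda X\cdot\na_X+\cT)H=\nu\cL H+\nu\cQ+\chi\cE-\big((U+\Sigma\xi)\cdot\na_X\Psi\big)H,
\end{equation}
where
\[
\cQ=Q(h,H)+Q(H,h_1),\qquad\cE=\nu Q(h_1,h_1)-(\pa_s+\lambda X\cdot\na_X+\cT)h_1 .
\]
Note that $\cQ=\chi\,(Q(h,h)-Q(h_1,h_1))$ is microscopic.

\subsection{Functional spaces}
For functions of $\xi$, let $|g|_0^2=(g,g)$ and
\[
|g|_\sigma^2=\int\ang\xi^\gamma\big(\ang\xi^2g^2+|\na g|^2+|\xi\times\na g|^2\big)\mu^{-1}d\xi,\qquad|g|_*=\|\ang\xi^{\gamma+4}g\|_{L^2}.
\]
Put $|g|_m^2=\sum_{i\le m}|\na_\xi^ig|_0^2$, and define $|g|_{\sigma,m}$ and $|g|_{*,m}$ in the same way. Here $\na^i$ is the full tensor of derivatives of order $i$. We have $|Pg|_{\sigma,m}\les|Pg|_0$. For $\tilde g=\mu^{-1/2}g$, integration by parts gives $|\na g|_0^2=\|\na\tilde g\|_{L^2}^2+\frac14\|\xi\tilde g\|_{L^2}^2+\frac32\|\tilde g\|_{L^2}^2$. With Sobolev's inequality, this shows that
\begin{equation}\label{eq:herm}
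|\xi g|_0\le2|\na g|_0,\qquad|g(\xi)|\les\mu(\xi)^{1/2}|g|_2 .
\end{equation}
The inner product
\[
\ip g{g'}_m=(Pg,Pg')+\sum_{i\le m}\epsilon^i(\na^ig^\perp,\na^ig'^\perp)
\]
induces a norm equivalent to $|\cdot|_m$. The constant $\epsilon$ is fixed in Lemma~\ref{lem:coer}.

For functions of $(X,\xi)$ we use the pointwise quantity $[G]_k^2=\sum_{j\le k}\vp^{2j}|\na_X^jG|_{k-j}^2$ and its analogues $[G]_{\sigma,k}$ and $[G]_{*,k}$. The spatial weights are
\[
w=\ell^{-2\beta}\vp^{-3}(1+\vp^{-1/2}),\qquad w_j=\epsilon_1^j\vp^{2j}w,
\]
with $\epsilon_1$ fixed in Section~\ref{sec:energy}. Let $\{G,G'\}=\sum_{j\le k}\int w_j\ip{\na_X^jG}{\na_X^jG'}_{k-j}\,dX$, and define
\begin{gather*}
E_k=\{H,H\}\asymp\int w[H]_k^2\,dX,\qquad
D_k=\int w\big(\nu[H^\perp]_{\sigma,k}^2+\vp^{-1/2}[H]_k^2\big)dX,\\
K_k^2=\int_{|x-y|\le4\delta}w[h]_{*,k}^2\,dX .
\end{gather*}
The quantity $K_k$ has no cutoff and no Gaussian weight. Note that
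\begin{equation}\label{eq:phys}
w_j|\na_X^jG|^2dX\asymp\ell^{2j-3-2\beta}|\na_x^jG|^2dx .
\end{equation}
On a fixed shell around $y$, these are therefore ordinary Sobolev norms in $x$, uniformly in time.

Enlarging $\beta$ strengthens the theorem, so we assume from now on that
\begin{equation}\label{eq:beta}
\max\big(\tfrac12\beta_*,\ \beta_*-\tfrac12\big)<\beta<\beta_*,\qquad\kappa:=2\lambda(\beta_*-\beta)\in(0,1).
\end{equation}

\subsection{Steps and ideas of the proof}
We take two ideas from \cite{BCGJVY}. The perturbation is split into a macroscopic part, with finitely many unstable modes, and a strongly damped microscopic part. The cubic velocity growth produced by transport is absorbed by the Landau dissipation, because $\gamma+2>3$. The localization rests on three further steps.

\emph{Step 1. One energy near each point.} The local Knudsen number $\ell^{\beta_*}$ is small on the whole ball $|x-y|\le4\delta$. The nonlinear term requires $\beta>\beta_*/2$, while the source $S$ would require $\beta<\beta_*/2$. Subtracting $h_1$ relaxes the second condition to $\beta<\beta_*$.

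\emph{Step 2. A large-data estimate elsewhere.} Away from $Z$ the data are smooth uniformly in $T$, so the solution moves only by $O(T)$. We prove this with the weights $e^{d\ang v^p}$, without any smallness.

\emph{Step 3. Matching the weights.} Step 1 needs a Gaussian weight, which Step 2 does not provide. The very flat cutoff $\chi=e^{-\Psi}$ closes this gap. Where $\Psi\le|\xi|^2$, the cutoff error is absorbed by the dissipation. Where $\Psi>|\xi|^2$, the factor $\chi$ cancels the Gaussian weight, and Step 2 applies.

The unstable modes at all points of $Z$ are then removed by one application of Brouwer's theorem. The parameters are chosen in the order $k,\epsilon,\epsilon_1,R_1,\beta,\delta,T$, where $R_1$ appears in Proposition~\ref{prop:macro}. Constants written $c$, $C$ or implied by $\les$ do not depend on $\delta$, $T$ or $s$ unless we say so. Constants $C_\delta$ may depend on $\delta$.

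\section{Linear stability estimates for the macroscopic part}\label{sec:macro}

Expand a macroscopic function $W$ in the orthonormal basis
\[
|\xi|^2\mu/\sqrt{15},\qquad\xi_1\mu,\ \xi_2\mu,\ \xi_3\mu,\qquad(|\xi|^2-5)\mu/\sqrt{10},
\]
with coefficients $(W_0,W',W_4)\in\R\times\R^3\times\R$. Computing Gaussian moments gives
\[
\cT_0W:=P\cT W=U\cdot\na W+\sC\,(\Div W',\na W_0,0)+\mathsf ZW,
\]
where the matrix $\mathsf Z$ is linear in $(\na U,\na\Sigma)$.

\subsection{Weighted coercivity}

\begin{lemma}\label{lem:point}
For each $j\ge0$, with $C$ independent of $j$,
\[
-\na^j\cT_0W\cdot\na^jW\le(C\vp^{-r}-j\Lambda)|\na^jW|^2-\Div(J_j+J_j')+C_j|\na^jW|\sum_{i<j}\vp^{i-j-r}|\na^iW|,
\]
where $|J_j|\le\frac12(|U|+\sC)|\na^jW|^2$, $J_0'=0$, and $|J_j'|\le C_j\vp^{-r}|\na^jW||\na^{j-1}W|$.
\end{lemma}

\begin{proof}
Apply the Leibniz rule to $\na^j\cT_0W\cdot\na^jW$. The terms with no derivative on the coefficients equal $\Div J_j+O(\vp^{-r}|\na^jW|^2)$, with $J_j=\frac12U|\na^jW|^2+\sC\,\na^jW_0\cdot\na^jW'$. The terms with one derivative on $U$ or $\sC$ equal $j$ times the sum, over the components $V$ of $\na^{j-1}W$, of
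\[
\pa_iU_l\,\pa_lV\cdot\pa_iV+2\pa_i\sC\,\pa_iV_l'\,\pa_lV_0+\pa_i\sC\,\big(\pa_lV_l'\,\pa_iV_0-\pa_iV_l'\,\pa_lV_0\big).
\]
The first two terms add up to at least $\Lambda|\na V|^2$. The third is
\[
\pa_l(\pa_i\sC\,V_l'\,\pa_iV_0)-\pa_i(\pa_i\sC\,V_l'\,\pa_lV_0)+O(|\na^2\sC||V||\na V|),
\]
which defines $J_j'$. All remaining terms are bounded by the last sum, by \eqref{eq:decay}.
\end{proof}

The operator $\pa_s+\lambda X\cdot\na$ contributes the following coefficient to the energy estimate of order $j$. With $\varkappa=1-X\cdot\na\vp/\vp=(R+\ang X^{-1})/\vp$,
\begin{equation}\label{eq:Theta}
\begin{aligned}
\Theta_j:=\frac{\pa_sw_j+\lambda\Div(Xw_j)}{2w_j}-j\lambda
&=-\lambda\big(j-\tfrac32-\beta\big)\varkappa-\frac{\lambda(1-\varkappa)}{4(1+\vp^{1/2})}\\
&\le\frac{C-j\lambda R}{\vp}-\frac\lambda8\vp^{-1/2}.
\end{aligned}
\end{equation}
Here $C$ is independent of $j$ and of $\beta\in(0,\beta_*)$.

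\begin{proposition}\label{prop:macro}
There is $k_0\ge9$ with the following property. For $k\ge k_0$ and $\epsilon_1\in(0,1]$ there are $c,C>0$ and $R_1\ge(C_1+2)/\lambda$, independent of $\beta$, such that every smooth compactly supported macroscopic $W$ satisfies
\[
\sum_{j\le k}\int w_j\Theta_j|\na^jW|^2-\{\cT W,W\}\le-c\int w\vp^{-1/2}[W]_k^2+Ce^{2\lambda\beta s}\|W\|_{H^{k-1}(B_{R_1})}^2 .
\]
Moreover $\Theta_j\le-\frac\lambda{16}\vp^{-1/2}+C\mathbf 1_{B_{R_1}}$.
\end{proposition}

\begin{proof}
We have $\{\cT W,W\}=\sum_j\int w_j\na^j\cT_0W\cdot\na^jW$. Integrate Lemma~\ref{lem:point} against $w_j$, and use $|\na w_j|\le(2j+C)w_j/\vp$. By \eqref{eq:Theta} and \eqref{eq:R}, the total coefficient of $w_j|\na^jW|^2$ is at most
\[
\frac{C_0-j(\lambda R-|U|-\sC+\vp\Lambda)}{\vp}-\frac\lambda8\vp^{-1/2}\le\frac{C_0-j}{\vp}-\frac\lambda8\vp^{-1/2},
\]
with $C_0$ independent of $j$, $k$, $\epsilon_1$ and $\beta$. Take $k_0\ge C_0$. The other terms are at most $C\int w\vp^{-r}[W]_k[W]_{k-1}$. By Young's inequality, the left side of the claimed estimate is at most
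\[
-2c\int w\vp^{-1/2}[W]_k^2+C\int w\vp^{-1}[W]_{k-1}^2 .
\]
Outside a large ball $B_{R_1}$ the second integrand is absorbed by half of the first. On this ball $w\asymp e^{2\lambda\beta s}$. The last claim follows from \eqref{eq:Theta} after enlarging $R_1$.
\end{proof}

\subsection{Hyperbolic decomposition}
Let $\cX=H^{k-1}(B_{R_1};\R^5)$ and $\cL_E=-\lambda X\cdot\na-\cT_0$.

\begin{proposition}\label{prop:semi}
If $k_0$ is large enough, the equation $\pa_sW=\cL_EW$, with no boundary condition, defines a strongly continuous semigroup on $\cX$. For all but finitely many $\beta\in(0,\beta_*)$, there are $\eta_0>0$ and a finite-rank projection $\Pi$ commuting with the semigroup such that
\begin{equation}\label{eq:dich}
\|e^{s\cL_E}(1-\Pi)\|\le Ce^{-(\lambda\beta+\eta_0)s},\qquad\|e^{-s\cL_E}\Pi\|\le Ce^{(\lambda\beta-\eta_0)s},\qquad s\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
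Integrate Lemma~\ref{lem:point} over $B_{R_1}$. Since $\lambda R_1-|U|-\sC\ge2$, the total boundary term is at most
\[
\int_{\pa B_{R_1}}\big(-|\na^jW|^2+C_j|\na^jW||\na^{j-1}W|\big)\le C_j\|W\|_{H^j}\|W\|_{H^{j-1}},
\]
by Young's inequality and the trace inequality. By \eqref{eq:rep}, smooth solutions therefore satisfy
\begin{equation}\label{eq:ball}
\tfrac12\tfrac d{ds}\|\na^jW\|_{L^2}^2\le(C-c_0j)\|\na^jW\|_{L^2}^2+C_j\|W\|_{H^j}\|W\|_{H^{j-1}} .
\end{equation}
Here $C$ is independent of $j$ and $R_1$, and the last term is absent for $j=0$. The case $j=0$ gives uniqueness. For existence, extend the datum to $\R^3$, solve, and restrict. This is possible because in the variable $e^{-\lambda s}X$ the system is symmetric hyperbolic, with coefficients that are bounded with all derivatives on bounded time intervals. We obtain a strongly continuous semigroup on every $H^j(B_{R_1})$.

Choose $k_0$ with $c_0(k_0-1)\ge C+\lambda\beta_*+2$. Then \eqref{eq:ball} with $j=k-1$ gives
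\[
\|e^{s\cL_E}W\|_{\cX}\le Ce^{-(\lambda\beta_*+1)s}\|W\|_{\cX}+C(s)\|W\|_{H^{k-2}} .
\]
The embedding $\cX\subset H^{k-2}$ is compact. By Nussbaum's formula \cite{Nus}, the essential growth bound is thus at most $-\lambda\beta_*-1$. Apply the structure theorem for quasi-compact semigroups \cite[Theorem V.3.1]{EN}. It shows that the spectrum in $\operatorname{Re}z\ge-\lambda\beta_*-\frac12$ consists of finitely many eigenvalues of finite algebraic multiplicity, and that the semigroup is $O(e^{-(\lambda\beta_*+1/2)s})$ on the complementary invariant subspace. If no eigenvalue has real part $-\lambda\beta$, let $\Pi$ be the spectral projection for $\operatorname{Re}z>-\lambda\beta$. It is real, and it satisfies \eqref{eq:dich}.
\end{proof}

\section{Estimates of the collision operator}\label{sec:coll}

We use the following consequence of \cite[Lemma 5 and Corollary 1]{Guo}, which hold for all $\gamma\ge-3$:
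\begin{equation}\label{eq:gap}
\cL P=P\cL=0,\qquad-(\cL g,g)\ge c|g^\perp|_\sigma^2 .
\end{equation}

\begin{lemma}\label{lem:tri}
$|(\na^iQ(h,g),g')|\les\sum_{i_1+i_2=i}|\na^{i_1}h|_*\,|\na^{i_2}g|_\sigma\,|g'|_\sigma$.
\end{lemma}

\begin{proof}
Since $\pa Q(h,g)=Q(\pa h,g)+Q(h,\pa g)$, it suffices to treat $i=0$. We have
\[
(Q(h,g),g')=-\int(A[h]\na g-\mathsf b[h]g)\cdot(\na g'+\xi g')\,\mu^{-1}d\xi .
\]
The identity $e\cdot\Phi(z)e'=|z|^\gamma(z\times e)\cdot(z\times e')$ and the bound $\int\ang\xi^{\gamma+2}|h|\les|h|_*$ give
\[
|e\cdot A[h]e'|\les|h|_*\ang\xi^\gamma(|e|+|\xi\times e|)(|e'|+|\xi\times e'|),\qquad|\mathsf b[h]|\les|h|_*\ang\xi^{\gamma+1}.
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:coer}
Given $k$, there are $\epsilon,c>0$ such that $-\ip{\cL g}g_m\ge c|g^\perp|_{\sigma,m}^2$ for all $m\le k$.
\end{lemma}

\begin{proof}
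We may assume that $g$ is microscopic, that is, $\int g\,(1,\xi,|\xi|^2)\,d\xi=0$. Integration by parts shows that all derivatives of $g$ are then microscopic. By \eqref{eq:gap}, the Leibniz rule and Lemma~\ref{lem:tri},
\[
-(\na^i\cL g,\na^ig)\ge c|\na^ig|_\sigma^2-C|\na^ig|_\sigma\sum_{i'<i}|\na^{i'}g|_\sigma .
\]
Multiply by $\epsilon^i$, sum over $i\le m$, and take $\epsilon$ small.
\end{proof}

\begin{lemma}\label{lem:corr}
The corrector $h_1$ exists, and for all $j$ and $m$,
\begin{equation}\label{eq:corr}
\vp^j|\na_X^jh_1|_{\sigma,m}\les\ell^{\beta_*},\qquad\vp^j|\na_X^j\cE|_m\les\vp^{-r}\ell^{\beta_*}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V_n$ be the space of microscopic functions equal to $\mu$ times a polynomial of degree at most $n$, and let $S_0\in V_3$. By \eqref{eq:gap} there is $g_n\in V_n$ with $\cL g_n+S_0\perp V_n$. The space $V_n$ is spanned by functions of pure Hermite degree. If $g'$ has pure degree $n'$, then
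\[
(\na^ig,\na^ig')=(n'+3)\cdots(n'+2+i)\,(g,g').
\]
Hence $\cL g_n+S_0$ is also orthogonal to $V_n$ for every $\ip\cdot\cdot_m$. Lemma~\ref{lem:coer} now bounds $|g_n|_{\sigma,m}$ for each $m$, uniformly in $n$. A weak limit $g$ is microscopic and solves $\cL g=-S_0$. By \eqref{eq:herm}, $\mu^{-1/2}g$ is a Schwartz function.

Thus $h_1$ is a finite combination of such functions, and its coefficients are the entries of $\nu^{-1}\na(U,\Sigma)$. By \eqref{eq:decay} and \eqref{eq:nu}, this gives the first bound in \eqref{eq:corr}, and the second bound for $\cT h_1$ and $\nu Q(h_1,h_1)$. Finally, \eqref{eq:prof} gives
\[
(\lambda X\cdot\na+1)\na(U,\Sigma)=O(\vp^{-2r}),\qquad(\pa_s+\lambda X\cdot\na+1)\nu=O(\nu\vp^{-r}),
\]
and each further derivative gains $\vp^{-1}$. Therefore $(\pa_s+\lambda X\cdot\na)h_1$ satisfies the second bound too.
\end{proof}

\section{The localized energy estimate}\label{sec:energy}

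\begin{proposition}\label{prop:energy}
Let $k\ge k_0$. Suppose that $F$ comes from a solution $f$ with values in $\cG$, and that $\mu^{-1/2}H$ is a Schwartz function, locally uniformly in $s$. If $\delta$ is small depending on $k$, and $s$ is large depending on $k$ and $\delta$, then
\begin{equation}\label{eq:energy}
\begin{aligned}
\frac{dE_k}{ds}+cD_k\le{}&C\delta^{\beta-\beta_*/2}\big(K_{k-1}D_k+K_kD_{k-1}^{1/2}D_k^{1/2}\big)\\
&+Ce^{2\lambda\beta s}\|PH\|_{H^{k-1}(B_{R_1})}^2+C_\delta e^{-\kappa s}(1+K_k^2).
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Put $W=PH$. From \eqref{eq:H},
\[
\frac12\frac{dE_k}{ds}=\sum_{j\le k}\int w_j\Theta_j\ip{\na^jH}{\na^jH}_{k-j}-\{\cT H,H\}+\{\nu\cL H+\nu\cQ+\chi\cE,H\}+I_\chi,
\]
where $I_\chi$ comes from the last term of \eqref{eq:H}. Since $[H]_{\sigma,k}\les[H^\perp]_{\sigma,k}+[H]_k$, \eqref{eq:nu} and \eqref{eq:beta} give
\begin{equation}\label{eq:small}
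\ell^\beta\nu^{1/2}[H]_{\sigma,k}\les\delta^{\beta-\beta_*/2}\big(\nu^{1/2}[H^\perp]_{\sigma,k}+\vp^{-1/4}[H]_k\big).
\end{equation}
The same bound holds with $k-1$ in place of $k$. Since $\vp^{-r}\asymp\nu\ell^{\beta_*}\les\nu\ell^\beta$, it follows that
\begin{equation}\label{eq:cross}
\int w\vp^{-r}[H]_{\sigma,k}[H^\perp]_{\sigma,k}\les\delta^{\beta-\beta_*/2}D_k .
\end{equation}

\smallskip\noindent\textbf{Linear collision term.}
Apply Lemma~\ref{lem:coer} to $\nu\cL\na^jH$. The remaining terms of $\na^j(\nu\cL H)$ contain $\cL\na^{j'}H^\perp$ with $j'<j$. By \eqref{eq:nu} and Lemma~\ref{lem:tri}, each contributes at most
\[
C\epsilon_1^{1/2}\int\nu\,w_{j'}^{1/2}|\na^{j'}H^\perp|_{\sigma,k-j'}\;w_j^{1/2}|\na^jH^\perp|_{\sigma,k-j}.
\]
Fix $\epsilon_1$ small, independently of $\beta$. Then $\{\nu\cL H,H\}\le-c\int w\nu[H^\perp]_{\sigma,k}^2$.

\smallskip\noindent\textbf{Transport terms.}
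We claim that
\begin{equation}\label{eq:sym}
|\{\cT G,G'\}+\{\cT G',G\}|\les\int w\vp^{-r}[G]_{\sigma,k}[G']_{\sigma,k}.
\end{equation}
The terms containing $\mathsf B$ obey this bound, because $\mathsf B$ is quadratic in $\xi$ and $\ang\xi^2\le\ang\xi^{\gamma/2}\ang\xi^{\gamma/2+1}$. So do the terms in which an $X$-derivative falls on $U$ or $\Sigma$. The terms with $U\cdot\na\na^jG$ are handled by integration by parts in $X$.

There remains $\Sigma\ip{\xi_l\pa_l\na^jG}{\na^jG'}_m$ with $m=k-j$. The form $\mathfrak s_l(g,g')=\sum_{i\le m}\epsilon^i(\xi_l\na^ig,\na^ig')$ is symmetric. It equals $\ip{\xi_lg}{g'}_m$ if $m=0$. If $m\ge1$, then
\[
|\ip{\xi_lg}{g'}_m-\mathfrak s_l(g,g')|\les|g|_{m-1}|g'|_m .
\]
Indeed, the difference consists of commutators $[\na^i,\xi_l]$ and of terms containing $P$, and in the latter all derivatives can be removed from $g$ by integration by parts in $\xi$. For $g=\pa_l\na^jG$ this error involves at most $k$ derivatives of $G$, so it obeys \eqref{eq:sym}. After symmetrization the main term is $\Sigma\,\pa_l\mathfrak s_l(\na^jG,\na^jG')$, which we integrate by parts. This proves \eqref{eq:sym}.

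By \eqref{eq:sym} and \eqref{eq:cross}, $\{\cT H,H\}=\{\cT W,W\}+O(\delta^{\beta-\beta_*/2}D_k)$. The $\Theta_j$ terms split into a macroscopic and a microscopic part. Apply Proposition~\ref{prop:macro} to both, and note that $\mathbf 1_{B_{R_1}}\les e^{-\lambda\beta_*s}\nu$. The first two terms in the energy identity are then at most
\[
-c\int w\vp^{-1/2}[H]_k^2+Ce^{2\lambda\beta s}\|W\|_{H^{k-1}(B_{R_1})}^2+C\big(\delta^{\beta-\beta_*/2}+e^{-\lambda\beta_*s}\big)D_k .
\]

\smallskip\noindent\textbf{Nonlinear terms.}
Since $\cQ$ is microscopic,
\[
\{\nu\cQ,H\}=\sum_{i+j\le k}\epsilon^i\int w_j\big(\na_X^j\na_\xi^i(\nu\cQ),\na_X^j\na_\xi^iH^\perp\big),
\]
and we apply Lemma~\ref{lem:tri} to the two parts of $\cQ$. By \eqref{eq:corr}, the part $Q(H,h_1)$ is bounded by the left side of \eqref{eq:cross}.

For $Q(h,H)$, cover the spatial support of $H$, with bounded overlap, by balls $\mathcal B$ of radius $\ang{X_0}/10$ centered at points $X_0$ of the support. These balls lie in $\{|x-y|\le4\delta\}$. On each of them $\vp$, $\ell$ and $\nu$ are comparable to constants, and $\int_{\mathcal B}\vp^{-3}[h]_{*,n}^2\les\ell^{2\beta}K_n^2$. We use the embedding $H^2\subset L^\infty$ in $X$, rescaled to $\mathcal B$. If $h$ carries at most $k-3$ derivatives, we bound it in $L^\infty_X$ by $\ell^\beta K_{k-1}$. Otherwise $H$ carries at most two derivatives, and we bound it in $L_X^\infty$ using $[H]_{\sigma,k-1}$. Using \eqref{eq:small} and summing over the balls, we obtain the first term on the right of \eqref{eq:energy}.

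\smallskip\noindent\textbf{Cutoff term.}
Let $\mathcal S=\{2\delta\le|x-y|<3\delta\}$, and put $|G|_{(k)}^2=\sum_{i+j\le k}\vp^{2j}|\na_X^j\na_\xi^iG|^2$, pointwise in $(X,\xi)$. The projection $P$ is bounded on $L^2(\ang\xi^{\pm1}\mu^{-1})$ and has smooth finite-dimensional range. Hence \eqref{eq:Psi} gives
\[
|I_\chi|\les\int_{\mathcal S}\int w\vp^{-r}(1+\Psi)^{(\gamma+1)/2}\ang\xi\,|H|_{(k)}^2\,\mu^{-1}\,d\xi\,dX .
\]
Where $\Psi\le|\xi|^2$ we have $(1+\Psi)^{(\gamma+1)/2}\ang\xi\le\ang\xi^{\gamma+2}$. This region contributes at most
\[
C\int_{\mathcal S}w\vp^{-r}[H]_{\sigma,k}^2\le C\big(\delta^{\beta_*}+\sup_{\mathcal S}\vp^{-1/2}\big)D_k .
\]
Where $\Psi>|\xi|^2$ we have $\mu^{-1}\les e^{\Psi/2}$, whereas $|H|_{(k)}\les(1+\Psi)^Ce^{-\Psi}|h-h_1|_{(k)}$. There the integrand is at most $Cw\vp^{-r}|h-h_1|_{(k)}^2$. By \eqref{eq:corr},
\begin{equation}\label{eq:h1}
\int_{|x-y|\le4\delta}w[h_1]_{\sigma,k}^2\les\int_{\ell\les\delta}\vp^{-3}\ell^{2(\beta_*-\beta)}dX\les\delta^{2(\beta_*-\beta)}.
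\end{equation}
Since $\vp\asymp\delta e^{\lambda s}$ on $\mathcal S$ and $\lambda r=1$, the second region contributes at most $C_\delta e^{-s}(1+K_k^2)$.

\smallskip\noindent\textbf{Residual.}
By \eqref{eq:corr} and \eqref{eq:beta},
\[
|\{\chi\cE,H\}|^2\les D_k\int\vp^{-5/2-2r}\ell^{2(\beta_*-\beta)}dX\les e^{-\kappa s}D_k .
\]
Add the five estimates, and take first $\delta$ small and then $s$ large. This proves \eqref{eq:energy}.
\end{proof}

\section{Construction of the blowup solution}\label{sec:constr}

Fix $k=k_0$, and enlarge $\beta$ slightly so that \eqref{eq:dich} holds. Take $\delta$ so small that the balls of radius $5\delta$ about the points of $Z$ are embedded and disjoint. Each $y\in Z$ has its own $F$, $h$ and $H$. From now on $E_k$, $D_k$ and $K_k^2$ denote the sums over $Z$. We use the norms $\|\cdot\|_{k,d}$ of \eqref{eq:norm}, together with Lemma~\ref{lem:lin} and Proposition~\ref{prop:lwp}.

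\subsection{Initial data}
Restrictions of functions in $C_c^\infty(B_{2R_1})$ are dense in $\cX$. There is therefore a linear map $a\mapsto W_a$ from the range of $\Pi$ to macroscopic fields in $C_c^\infty(B_{2R_1})$ with $\Pi W_a=a$. Our parameter $a=(a_y)_{y\in Z}$ ranges over the compact convex set
\[
\mathcal P=\big\{a:\ a_y\in\operatorname{ran}\Pi,\ \ \|a_y\|_\cX\le\delta e^{-\lambda\beta s_0}\big\}.
\]
Let $\zeta\in C_c^\infty(B_5)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_4$. For $|x-y|\le5\delta$ set
\begin{equation}\label{eq:data}
\fin=\Big(1-\zeta\Big(\frac{x-y}\delta\Big)\Big)\fbg+\zeta\Big(\frac{x-y}\delta\Big)\alpha F_{\mathrm{in}},\qquad F_{\mathrm{in}}=\zeta(\xi/s_0)\,(\mu+W_{a_y}),
\end{equation}
and set $\fin=\fbg$ elsewhere. To obtain positive data, use $F_{\mathrm{in}}=\mu+\zeta(\xi/s_0)W_{a_y}$ instead. The proof is the same for both choices.

For small $T$ we have $|W_{a_y}|\le\mu/2$ on $|\xi|\le5s_0$. Hence $0\le\fin\in\cG$, and Theorem~\ref{thm:main}(a) holds. By \eqref{eq:decay}, all seminorms of $\fin$ on $\{\operatorname{dist}(x,Z)\ge\delta/2\}$ are bounded uniformly in $T$ and $a$. If $\gamma\ge4$, the density of $\fin$ is at least $c_\delta>0$. The velocity cutoff changes $H(s_0)$ by $O(e^{-s_0^2})$ in all the norms that we use. With \eqref{eq:h1}, this gives for small $T$
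\begin{equation}\label{eq:init}
E_k(s_0)+e^{2\lambda\beta s_0}\|PH(s_0)\|_\cX^2\les\delta^{2(\beta_*-\beta)},\qquad\Pi PH(s_0)=a_y+\mathfrak r(a_y),
\end{equation}
where $\mathfrak r$ is affine and $\|\mathfrak r(a_y)\|_\cX\les e^{-s_0^2}$. Let $f$ be the maximal solution with datum $\fin$, given by Proposition~\ref{prop:lwp}.

\subsection{Gaussian tails near the singular points}
The local theory gives only sub-Gaussian decay, so we must first check that $E_k$ is finite. The identity $Q(\mu,\mu)=0$ reads $\xi\cdot A[\mu]\xi=\tr A[\mu]-\mathsf c[\mu]$. Also $|\xi\cdot A[h]\xi|+|\tr A[h]|\les|h|_*\ang\xi^{\gamma+2}$. Hence there is $\eta_*>0$ such that $|h|_*<\eta_*$ implies
\begin{equation}\label{eq:coef}
\tr A[F]\asymp\ang\xi^{\gamma+2},\qquad\xi\cdot A[F]\xi\le\tfrac76\tr A[F],\qquad\mathsf c[F]\les\ang\xi^\gamma,\qquad\int F\,d\xi\ge\tfrac12 .
\end{equation}
Call $s_1\ge s_0$ \emph{admissible} for $a$ if the solution exists on $[s_0,s_1]$ and $|h|_*<\eta_*$ on $[s_0,s_1]\times\{|x-y|\le4\delta\}$ for all $y\in Z$. The time $s_0$ is admissible for small $T$. By Proposition~\ref{prop:lwp}, the admissible pairs $(a,s_1)$ form a relatively open set.

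\begin{lemma}\label{lem:tail}
On this set $\mu^{-1/2}H$ is a Schwartz function that depends continuously on $(a,s)$. In particular, $\cN(s):=\sup_{[s_0,s]}E_k+\int_{s_0}^sD_k$ is continuous in $(a,s)$.
\end{lemma}

\begin{proof}
We use a Gaussian barrier as in \cite{Sne}, localized in $x$. In this proof constants may depend on $\delta$, $T$ and $s_1$, and they are locally uniform in $a$. In the variables $(s,x,\xi)$, the function $F$ solves $\mathcal DF=0$ on $|x-y|<4\delta$, where
\[
\mathcal Dg=\pa_sg+\tau v\cdot\na_xg+\mathsf B\cdot\na_\xi g-\nu Q(F,g),\qquad|\tau v|\les\ang\xi,\quad|\mathsf B|\les\ang\xi^2,\quad\nu\asymp1 .
\]
Let $\Psi_1=(16\delta^2-|x-y|^2)^{-q}$, $b_1=\exp(\Psi_1-\frac38|\xi|^2)$ and $b_2=\ang\xi^{-n}$. For $n$ large, \eqref{eq:coef} gives
\[
Q(F,b_1)\le(C-c\ang\xi^{\gamma+2})b_1,\qquad Q(F,b_2)\le(C-\ang\xi^\gamma)b_2 .
\]
Since $\gamma>1$, we get $\mathcal Db_2\ge-Cb_2$. Where $b_1\le1$ we have $\Psi_1\le|\xi|^2$, and so $|\tau v\cdot\na\Psi_1|\les\ang\xi^{3+2/q}$. Since $3+2/q<\gamma+2$, we get $\mathcal Db_1\ge-Cb_1$ there.

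Take $M\ge\sup F$ with $Mb_1\ge F(s_0)$. For $\varepsilon>0$ let $\bar F=e^{(C+1)(s-s_0)}(Mb_1+\varepsilon b_2)$. Then $\bar F>F$ at time $s_0$, for large $|\xi|$, and near $|x-y|=4\delta$. At a first contact point we would have $\mathcal D\bar F\le\mathcal DF=0$. But $b_1\le1$ at such a point, so $\mathcal D\bar F>0$. Thus there is no contact point.

Letting $\varepsilon\to0$ gives $0\le F\les e^{-3|\xi|^2/8}$ on $|x-y|\le\frac72\delta$. All derivatives of $F$ are bounded, so interpolation shows that they are all $O(e^{-|\xi|^2/3})$ on $|x-y|\le3\delta$. Since $\frac13>\frac14$, the function $\mu^{-1/2}H$ is locally bounded in the Schwartz class. Continuity then follows from the continuity of $f$ in $\cG$.
\end{proof}

\subsection{Estimates away from the singular points}
Let $\chi_1,\chi_2$ be smooth functions of $x$ with values in $[0,1]$. We require $\chi_1=0$ where $\operatorname{dist}(x,Z)\le\delta$ and $\chi_1=1$ where $\operatorname{dist}(x,Z)\ge2\delta$. The function $\chi_2$ has the same properties with $\delta/2$ in place of $\delta$.

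On the shells $\delta/2\le|x-y|\le4\delta$, the fields $\tau^{\lambda-1}(U,\Sigma)$ are bounded with all $x$-derivatives, and the second is bounded below, uniformly in time. Passing between $\xi$ and $v$ there costs only polynomial weights. Recall also that $\chi=1$ on $|x-y|\le2\delta$, and that $\mu^{-1/2}$ dominates every $e^{d\ang v^p}$. From \eqref{eq:phys} and \eqref{eq:h1} we therefore obtain, for every $d$,
\begin{gather}
\|(\chi_2-\chi_1)f\|_{k,d}^2+\|(v\cdot\na\chi_1)f\|_{k,d}^2\le C_{\delta,d}(1+E_k),\label{eq:overlap}\\
K_k^2\le C_\delta\big(1+E_k+\|\chi_1f\|_{k,1}^2\big).\label{eq:K}
\end{gather}
These bounds hold at every order $k$.

\begin{lemma}\label{lem:ext}
Let $\delta$ and then $T$ be small. If $s$ is admissible and $\cN(s)\le2$, then at time $s$
\[
\|\chi_1(f-\fin)\|_{k,1}\le C_\delta T,\qquad K_k\le C,\qquad\sup_{|x-y|\le4\delta}|h|_*\le\eta_*/2 .
\]
Consequently, for each $a$, either all times are admissible or $\cN$ exceeds $2$ at an admissible time.
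\end{lemma}

\begin{proof}
The function $g=\chi_1(f-\fin)$ vanishes at $t=0$ and solves $(\pa_t+v\cdot\na_x)g=Q(\chi_2f,g)+\cR$, where
\[
\cR=Q(\chi_2f,\chi_1\fin)-\chi_1v\cdot\na_x\fin+(v\cdot\na\chi_1)(f-\fin).
\]
We have $\chi_2f=g+\chi_1\fin+(\chi_2-\chi_1)f$. As long as $\|g\|_{k,1}\le T^{1/2}$, \eqref{eq:overlap} therefore gives $\|\chi_2f\|_{k,1}+\|\cR\|_{k,2}\le C_\delta$. If $\gamma\ge4$, the density of $f$ is also at least $c_\delta$: near $Z$ by \eqref{eq:coef}, and elsewhere because $f=\fin+g$. Lemma~\ref{lem:lin} with $d_0=2$ now gives $\|g\|_{k,1}\le C_\delta T$. For small $T$ this improves the assumed bound, and the first claim follows by continuity.

On $2\delta\le|x-y|\le4\delta$ we have $f-\alpha\cM=g+(\fin-\alpha\cM(0))+\alpha(\cM(0)-\cM(t))$. The last term is $O(C_\delta T)$ with all derivatives and polynomial weights, because the Euler equations express the time derivatives of $\tau^{\lambda-1}(U,\Sigma)$ through space derivatives. The middle term is smaller still. This shell thus contributes at most $C_\delta T^2$ to $K_k^2$, and $|h|_*\le C_\delta T$ on it. On $|x-y|\le2\delta$ we have $h=H+h_1$, so $E_k\le2$ and \eqref{eq:h1} give $K_k\le C$. Sobolev's inequality on the balls $\mathcal B$ then gives $|h|_*\les\ell^\beta\les\delta^\beta$ there. This proves the second and third claims.

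Suppose finally that the admissible times form a bounded interval $[s_0,s_*)$ on which $\cN\le2$. Then $\|f\|_{9,1}$ is bounded on this interval, and the density is bounded below if $\gamma\ge4$. By Proposition~\ref{prop:lwp} the solution extends past $s_*$. The third claim makes $s_*$ admissible, which is a contradiction.
\end{proof}

\subsection{The fixed point argument}
On $B_{R_1}$ we have $\chi=1$, and so $W:=PH=Ph$. Applying $P$ to \eqref{eq:h} gives
\[
\pa_sW=\cL_EW+\cF,\qquad\cF=-P\cT(H^\perp+h_1).
\]
The norm of $\cX$ involves only $k-1$ derivatives, and $\nu\asymp e^{\lambda\beta_*s}$ on $B_{R_1}$. Hence
\[
e^{2\lambda\beta s}\|\cF\|_\cX^2\les e^{-\lambda\beta_*s}D_k+e^{-\kappa s}.
\]
Let $\phi_a(s)=\min\{1,(3-2\cN(s))_+\}$ if $s$ is admissible, and $\phi_a(s)=0$ otherwise. The function $\cN$ is nondecreasing in $s$. By Lemmas~\ref{lem:tail} and~\ref{lem:ext}, $\phi_a\cF$ is therefore continuous on $\mathcal P\times[s_0,\infty)$. Moreover, since $\kappa<\lambda\beta_*$,
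\begin{equation}\label{eq:force}
\int_{s_0}^\infty e^{2\lambda\beta s}\|\phi_a\cF\|_\cX^2\,ds\les T^{\lambda\beta_*}+T^\kappa\les T^\kappa .
\end{equation}
Consider the map
\[
a\longmapsto\Big(-\mathfrak r(a_y)-\int_{s_0}^\infty e^{(s_0-s)\cL_E}\Pi\,\phi_a\cF_y\,ds\Big)_{y\in Z}.
\]
By \eqref{eq:dich} and \eqref{eq:force}, the integrals converge uniformly in $a$, and each component has norm at most $CT^{\kappa/2}e^{-\lambda\beta s_0}$. For small $T$ this is a continuous map of $\mathcal P$ into itself. Let $a$ be a fixed point given by Brouwer's theorem.

Let $s_1$ be admissible with $\cN(s_1)\le1$, so that $\phi_a=1$ on $[s_0,s_1]$. On this interval, Duhamel's formula, \eqref{eq:init} and the fixed point equation give
\[
W(s)=e^{(s-s_0)\cL_E}(1-\Pi)W(s_0)+\int_{s_0}^se^{(s-s')\cL_E}(1-\Pi)\cF\,ds'-\int_s^\infty e^{(s-s')\cL_E}\Pi\,\phi_a\cF\,ds'.
\]
By \eqref{eq:dich}, \eqref{eq:init}, \eqref{eq:force} and Young's convolution inequality,
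\[
\int_{s_0}^{s_1}e^{2\lambda\beta s}\|W\|_\cX^2\,ds\les\delta^{2(\beta_*-\beta)}+T^\kappa .
\]
Lemma~\ref{lem:ext} gives $K_k\le C$, so the first term on the right of \eqref{eq:energy} is absorbed when $\delta$ is small. Integrating \eqref{eq:energy}, we find
\[
\cN(s_1)\le C\delta^{2(\beta_*-\beta)}+C_\delta T^\kappa\le\tfrac12,
\]
once $\delta$ and then $T$ are small. By continuity, $\cN\le\frac12$ at all admissible times. By Lemma~\ref{lem:ext}, all times are admissible. Thus $f$ exists on $[0,T)$, and
\begin{equation}\label{eq:global}
\sup_{s\ge s_0}E_k+\int_{s_0}^\infty D_k\,ds\le\tfrac12,\qquad\sup_{t<T}\|\chi_2f\|_{k,1}<\infty .
\end{equation}

\subsection{Derivatives of all orders}
The solution is now fixed, and constants may depend on it.

\begin{lemma}\label{lem:high}
For all $n$ and $d$, and every $\tilde\chi\in C_b^\infty(\Omega)$ that vanishes near $Z$, we have $\sup_{t<T}\|\tilde\chi f\|_{n,d}<\infty$.
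\end{lemma}

\begin{proof}
We prove this by induction on $n\ge k$, together with a second claim. There is $\delta_n\le\delta$ such that $\sup E_n+\int D_n\,ds<\infty$, when $\chi$, $\chi_1$, $\chi_2$ and the energies are built with $(n,\delta_n)$ in place of $(k,\delta)$. Given the second claim, it suffices to bound $\|\chi_1f\|_{n,d}$, because $E_n$ controls $f$ on every shell contained in $\{0<|x-y|\le2\delta_n\}$.

The function $g=\chi_1f$ solves $(\pa_t+v\cdot\na_x)g=Q(\chi_2f,g)+(v\cdot\na\chi_1)f$. For any large $d_0$, Lemma~\ref{lem:lin} and \eqref{eq:overlap} give
\begin{equation}\label{eq:hi1}
\|g(t)\|_{n,d(t)}^2\le C+C\int_0^t\big(1+E_n+\|g\|_{n,d(t')}^2\big)dt' .
\end{equation}
For $n=k$ this uses the bound on $\|\chi_2f\|_{k,1}$ in \eqref{eq:global}, and Gr\"onwall's inequality proves the base case. For $n>k$ it uses the bounds on $\|\chi_2f\|_{n-1,1}$ and $\|g\|_{n-1,d_0}$ from the induction hypothesis.

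Let $n>k$ and $\delta_n\le\delta_{n-1}/2$. By the induction hypothesis and \eqref{eq:h1}, the new $K_{n-1}$ is bounded independently of $\delta_n$, and the new $D_{n-1}$ is integrable. Choose $\delta_n$ so small that Proposition~\ref{prop:energy} applies at order $n$ and its term $K_{n-1}D_n$ is absorbed. The local norm in \eqref{eq:energy} is at most $CD_{n-1}$. For large $s$, Young's inequality and \eqref{eq:K} thus give
\begin{equation}\label{eq:hi2}
\frac{dE_n}{ds}+\frac c2D_n\le C(D_{n-1}+e^{-\kappa s})\big(1+E_n+\|g\|_{n,1}^2\big).
\end{equation}
By Lemma~\ref{lem:tail}, all these quantities are finite on bounded intervals of $s$. Since $dt=e^{-s}ds$, the coefficients in \eqref{eq:hi1} and \eqref{eq:hi2} are integrable in $s$. Gr\"onwall's inequality completes the induction.
\end{proof}

\subsection{Proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
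Part (a) was checked after \eqref{eq:data}, and uniqueness is part of Proposition~\ref{prop:lwp}. On $|x-y|\le2\delta$ we have $h=H+h_1$. By \eqref{eq:global}, \eqref{eq:corr}, Sobolev's inequality on the balls $\mathcal B$, and \eqref{eq:herm}, we get $|h|\les\ell^\beta\mu^{1/2}$ on $|x-y|\le\delta$. This is (c), and (d) follows by integration in $v$.

Part (c) and Lemma~\ref{lem:high} show that $f$ is bounded. Lemma~\ref{lem:high} also bounds all derivatives in $(x,v)$ away from $Z$, and the equation then bounds the time derivatives. So $f$ extends smoothly as claimed.

Finally, fix $v$. By (c), $f(t,y+\tau^\lambda X,v)\to\alpha\mu(U(X)/\Sigma(X))$ as $\tau\to0$. We have $U(0)=0$. Also $U(X_0)\ne0$ for some $|X_0|\le1$, since otherwise \eqref{eq:prof} would force $\Sigma(0)=0$. Comparing the values at $X=0$ and $X=X_0$ gives the lower bound in (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
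Take $\fbg=f_0$ and $Z=\{y\}$, with $y$ outside the spatial support of $f_0$. For small $\delta$, part (a) gives $0\le\fin-f_0\le2\alpha\cM(0,x-y,v)\mathbf 1_{|x-y|\le5\delta}$. By \eqref{eq:decay}, $\int\ang v^2\cM(0,x,v)\,dv\les|x|^{-5(r-1)}$ for $|x|\le1$, uniformly in $T$. This is integrable because $5(r-1)<3$. Take $\alpha$ and $T$ small. The decay in $x$ follows from Proposition~\ref{prop:lwp}(iii).
\end{proof}

We also verify the optimality claimed in Remark~\ref{rem:rate}. Suppose that \eqref{eq:rate} holds with $\beta>\beta_*$. Then $\mu^{-1/2}h$ and $\nu\mu^{-1/2}h$ tend to zero as $s\to\infty$, uniformly for bounded $X$. Test \eqref{eq:h} against a fixed function in $C_c^\infty$ of $(s-s_1,X,\xi)$, and let $s_1\to\infty$. Every term other than $S$ tends to zero, so $S\equiv0$. Then $\na\Sigma\equiv0$, which contradicts \eqref{eq:decay}.

\section{Local well-posedness for large data}\label{sec:lwp}

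We regard functions on $\mathbb T^3$ as periodic functions on $\R^3$. Define the uniformly local norms
\begin{equation}\label{eq:norm}
\begin{gathered}
\|g\|_{k,d}^2=\sup_{x_0}\sum_{i+j\le k}\iint m_{ij}^2|\na_x^i\na_v^jg|^2\,dx\,dv,\\
m_{ij}=\ang{x-x_0}^{-2}\ang v^{-(\gamma+2)(i+j)-pi}e^{d\ang v^p}.
\end{gathered}
\end{equation}
They generate the topology of $\cG$. The use of a hierarchy of polynomial weights, together with an exponential weight that decreases in time, is due to Chaturvedi \cite{Cha1}. We combine it with the friction in $Q$ and with Glaeser's inequality $|\na_xf|^2\le2f\sup_x|\na_x^2f|$ for $f\ge0$, in the spirit of Oleinik's estimates for degenerate parabolic equations \cite[\S3.2]{SV}.

\subsection{The linear estimate}

\begin{lemma}\label{lem:lin}
Let $k\ge9$, $0\le\varepsilon\le1$ and $\theta=\ang{\varepsilon v}^{-\gamma-4}$. Let $f,g,\cR\in C([0,t_1];\cG)$ satisfy $f\ge0$ and
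\[
\pa_tg+v\cdot\na_xg=\theta Q(f,g)+\cR,\qquad1+\|f\|_{k-1,1}\le M .
\]
If $\gamma\ge4$, assume that $\varrho=\int f\,dv\ge\varrho_0>0$ on the spatial support of $g$. There is a constant $C_k$, depending only on $k$ and $\gamma$, with the following property. If $d(t)=d_0-C_kMt\ge1$ on $[0,t_1]$, then
\[
\|g(t)\|_{k,d(t)}^2\le\|g(0)\|_{k,d_0}^2+C\int_0^t\big(\|g\|_{k,d}+\|f\|_{k,1}\|g\|_{k-1,d}+\|\cR\|_{k,d}\big)\|g\|_{k,d}\,dt',
\]
where $C=C(k,d_0,M,\varrho_0)$. The same estimate holds for the norm $\|\cdot\|_{0,d}$, without the middle term.
\end{lemma}

\begin{proof}
Write $f_*=f(t,x,v_*)$ and $z=v-v_*$. We have
\[
\theta\Phi(z)=\sum_{n=1}^3Y_n\otimes Y_n,\qquad Y_n=\theta^{1/2}|z|^{\gamma/2}e_n\times z .
\]
Uniformly in $\varepsilon$, $|\na^j\theta|\les\theta\ang v^{-j}$. Hence
\[
|Y_n|^2\les\theta\ang v^{\gamma+2}\ang{v_*}^{\gamma+2},\qquad|\na_vY_n|^2+|\na_v^2(\theta\Phi)|\les\theta\ang v^\gamma\ang{v_*}^{\gamma+2}.
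\]
Fix $x_0$, and define
\begin{gather*}
\mathfrak e=\sum_{i+j\le k}m_{ij}^2|\na_x^i\na_v^jg|^2,\qquad\mathfrak d_{ij}=m_{ij}^2\sum_n\int f_*\,|Y_n\cdot\na_v\na_x^i\na_v^jg|^2dv_*,\\
\Gamma_1=\theta\ang v^\gamma\int f_*\ang{v_*}^{\gamma+2}dv_*,\qquad\Gamma_2=M\theta\ang v^{\gamma+2-2p}.
\end{gather*}
We differentiate the equation and compute $\frac12\frac d{dt}\iint\mathfrak e$. Let $G$ be a component of $\na_x^i\na_v^jg$.

\smallskip\noindent\textbf{No derivative on the coefficients.}
Write $\theta m_{ij}^2=e^\psi$, and let primes denote derivatives with respect to $|v|^2/2$. Integration by parts gives
\[
\int Q(f,G)\,G\,e^\psi dv=-\int\na G\cdot A[f]\na G\,e^\psi dv+\frac12\int\mathcal V\,G^2e^\psi dv,
\]
where
\begin{align*}
\mathcal V&=A[f]:(\na^2\psi+\na\psi\otimes\na\psi)+2\mathsf b[f]\cdot\na\psi+\mathsf c[f]\\
&=\int f_*|z|^\gamma\Big[(\psi'^2+\psi'')|v\times v_*|^2+2\psi'(|v_*|^2-|v|^2)+2\gamma+6\Big]dv_* .
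\end{align*}
We have $\psi'=2dp\ang v^{p-2}+O(\ang v^{-2})$ and $\psi''=O(\ang v^{p-4})$. The bracket is therefore at most $C\ang v^{2p-2}\ang{v_*}^2-4\ang v^p$. Now use $2^{-\gamma}\ang v^\gamma-\ang{v_*}^\gamma\le|z|^\gamma\les\ang v^\gamma\ang{v_*}^\gamma$. Since $2p-2<p$ and all moments of $f$ are $O(M)$, Young's inequality gives
\[
\mathcal V\le-2c\varrho\ang v^{\gamma+p}+C .
\]
These terms thus contribute at most $\iint\big(-\sum\mathfrak d_{ij}-c\theta\varrho\ang v^{\gamma+p}\mathfrak e+C\mathfrak e\big)$.

\smallskip\noindent\textbf{One or two derivatives on $\theta A[f]$.}
By Glaeser's inequality and Sobolev's inequality,
\[
\int_{f_*>0}|\na_xf_*|^2f_*^{-1}\ang{v_*}^{\gamma+2}dv_*\les M .
\]
Note also that $m_{i-1,j+1}=\ang v^pm_{ij}$. If $G=\pa_vG'$, then
\[
m_{ij}|\pa_v(\theta A[f]):\na_v^2G'|\le2m_{ij}\sum_n\int f_*|\pa_vY_n|\,|Y_n\cdot\na_v\na_vG'|\,dv_*\les(\Gamma_1\mathfrak d_{ij})^{1/2}.
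\]
If $G=\pa_xG'$, then
\[
m_{ij}|\pa_x(\theta A[f]):\na_v^2G'|\le m_{ij}\sum_n\int|\pa_xf_*|\,|Y_n|\,|Y_n\cdot\na_v\na_vG'|\,dv_*\les(\Gamma_2\mathfrak d_{i-1,j+1})^{1/2}.
\]
In the same way,
\[
|\na_v^2(\theta A[f])|\les\Gamma_1,\qquad\ang v^{-p}|\na_x\na_v(\theta A[f])|\les(\Gamma_1\Gamma_2)^{1/2},\qquad\ang v^{-2p}|\na_x^2(\theta A[f])|\les\Gamma_2 .
\]
These three coefficients multiply derivatives of $g$ of types $(i,j)$, $(i-1,j+1)$ and $(i-2,j+2)$. Altogether this group contributes at most $\iint\big(\frac12\sum\mathfrak d_{ij}+C'(\Gamma_1+\Gamma_2)\mathfrak e\big)$, with $C'$ depending only on $k$ and $\gamma$.

By Young's inequality, $C'\Gamma_1\le\frac c2\theta\varrho\ang v^{\gamma+p}+C$. If $\gamma<4$, then $\gamma+2-2p=p$, so $\Gamma_2\le M\ang v^p$. If $\gamma\ge4$, then $\Gamma_2=M\theta\ang v^\gamma$ and $\varrho\ge\varrho_0$, so $C'\Gamma_2\le\frac c2\theta\varrho\ang v^{\gamma+p}+C$.

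\smallskip\noindent\textbf{Remaining collision terms.}
These have $n\ge3$ derivatives on $\theta A[f]$, or $n\ge1$ derivatives on $\theta\mathsf c[f]$. The coefficient is at most $C\ang v^{\gamma+2}\sum_{n'\le n}\|\ang v^{\gamma+4}\na^{n'}f\|_{L^2_v}$. The factor containing $g$ has fewer than $i+j$ derivatives, of which at most $i$ are in $x$. Its weight is therefore at least $\ang v^{\gamma+2}m_{ij}$.

If $n\le k-3$, we bound the coefficient in $L_x^\infty$ by $M$, and obtain $C\|g\|_{k,d}^2$. If $n\ge k-2$, the factor containing $g$ has at most four derivatives. We bound it in $L_x^\infty L_v^2$ at the cost of two more $x$-derivatives. The gain in weight is still at least $\ang v^{(\gamma+2)(n-4)-2p}\ge\ang v^{\gamma+2}$, since $n\ge7$. We obtain $C\|f\|_{k,1}\|g\|_{k-1,d}\|g\|_{k,d}$.

\smallskip\noindent\textbf{Transport.}
The commutators $[\na_v^j,v\cdot\na_x]$ and the derivative of the $x$-weight contribute at most $C'\iint\ang v^p\mathfrak e$. The time derivative of the weight contributes $-C_kM\iint\ang v^p\mathfrak e$. For $C_k$ large, the latter absorbs all terms of size $\ang v^p\mathfrak e$.

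Add these bounds, integrate in time, and take the supremum over $x_0$. At order zero there are no commutators, which gives the last statement.
\end{proof}

\subsection{Existence, uniqueness and continuation}

\begin{proposition}\label{prop:lwp}
Let $0\le f_0\in\cG$. If $\gamma\ge4$, assume that its density is bounded below, and consider only solutions that keep this property on compact time intervals. Then \eqref{eq:L} has a unique maximal nonnegative solution $f\in C([0,T_*);\cG)$, and the following hold.
\begin{enumerate}[\upshape(i)]
\item If $t_1\le T_*$ is finite, $\|f\|_{9,1}$ is bounded on $[0,t_1)$, and, when $\gamma\ge4$, the density is bounded below on $[0,t_1)$, then $t_1<T_*$.
\item If $t_1<T_*$, then all nonnegative data close to $f_0$ in $\cG$ have solutions on $[0,t_1]$. These depend continuously on the data in $C([0,t_1];\cG)$.
\item If $f_0\in C_c^\infty(\R^6)$, then $f(t)$ is a Schwartz function for $t<T_*$.
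\end{enumerate}
\end{proposition}

\begin{proof}
For $0<\varepsilon\le1$ consider the delayed equation
\[
\pa_tf_\varepsilon+v\cdot\na_xf_\varepsilon=\theta Q\big(f_\varepsilon(t-\varepsilon),f_\varepsilon\big),\qquad f_\varepsilon=f_0\ \text{ for }t\le0 .
\]
It is linear on each interval of length $\varepsilon$. In the variables $(x-tv,v)$ it has a nonnegative diffusion matrix, and its coefficients are bounded with all derivatives. Such an equation has a unique solution that is bounded with all derivatives, and it preserves nonnegativity \cite[\S\S3.1--3.2]{SV}. Since $\theta A=O(\ang v^{-2})$, the equation for $e^{d\ang v^p}f_\varepsilon$ is of the same type. Hence $f_\varepsilon$ exists for all times, is nonnegative, and takes values in $\cG$.

Apply Lemma~\ref{lem:lin} with $k=9$ and $d_0=2$. A continuity argument bounds $\|f_\varepsilon\|_{9,1}$ on an interval $[0,t_0]$, where $t_0$ depends only on $\|f_0\|_{9,2}$ and, if $\gamma\ge4$, on the lower bound for the density. That lower bound persists for a short time because $|\pa_tf_\varepsilon|\le C\ang v^{-4}$.

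Suppose now that $\|f_\varepsilon\|_{9,1}$ is bounded on some finite interval, with the density bounded below if $\gamma\ge4$. Lemma~\ref{lem:lin} with $k=9$ and large $d_0$ bounds every $\|f_\varepsilon\|_{9,d}$ there. For $k>9$ the estimate of the lemma is linear in the norms of order $k$. Induction on $k$ thus bounds all seminorms of $\cG$, uniformly in $\varepsilon$. By the Arzel\`a--Ascoli theorem a subsequence converges to a solution on $[0,t_0]$, which is Lipschitz in time with values in $\cG$. The same induction with $\varepsilon=0$ bounds all seminorms of any solution in terms of its datum and the quantities in (i). This proves (i).

The difference $g=f_1-f_2$ of two solutions solves the linear equation with coefficient $f_1$ and source $Q(g,f_2)$. Since $f_2\in\cG$, we have $\|Q(g,f_2)\|_{0,d}\le C\|g\|_{0,1}$. The estimate of order zero gives $\|g(t)\|_{0,1}\le C\|g(0)\|_{0,d_0}$, which proves uniqueness.

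For (ii), let $f_0^n\to f_0$ in $\cG$. As long as $\|f^n-f\|_{9,1}$ is below a small fixed constant, the solutions $f^n$ are bounded in $\cG$. Interpolating with the difference estimate shows that $f^n-f\to0$ in $\cG$ on this time interval. By continuity and (i), the interval contains $[0,t_1]$ for large $n$.

For (iii), repeat the estimate of order zero for $g=f$, with the $x$-weight $\ang x^m\ang{x/n}^{-m-2}$ in place of $\ang{x-x_0}^{-2}$. Its logarithmic gradient is bounded uniformly in $n$. Letting $n\to\infty$ gives $\ang x^mf\in L^2$ for every $m$. Interpolation with the bounds in $\cG$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, Forum Math. Pi 13 (2025).

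\bibitem{Caf} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980), 651--666.

\bibitem{CGN} F.-U. Caja-L\'opez, M. P. Gualdani, A. Nota, \emph{The Landau equation: well-posedness and singularities of homoenergetic solutions}, arXiv:2611.05236.

\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, \emph{Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$}, arXiv:2310.05325.

\bibitem{Cha1} S. Chaturvedi, \emph{Local existence for the Landau equation with hard potentials}, arXiv:1910.11866.

\bibitem{Cha2} S. Chaturvedi, \emph{Stability of vacuum for the Landau equation with hard potentials}, arXiv:2001.07208.

\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller, V. Vicol, \emph{Vorticity blowup in 2D compressible Euler equations}, arXiv:2407.06455.

\bibitem{CGJSY} J. Chen, M. P. Gualdani, S. Ji, W. Sun, J. Yang, \emph{Finite-time singularities in the non-cutoff Boltzmann equation with very hard potentials}, arXiv:2612.22151.

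\bibitem{EN} K.-J. Engel, R. Nagel, \emph{One-Parameter Semigroups for Linear Evolution Equations}, Springer, 2000.

\bibitem{GHS} W. Golding, C. Henderson, L. Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.

\bibitem{Guo} Y. Guo, \emph{The Landau equation in a periodic box}, Comm. Math. Phys. 231 (2002), 391--434.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

\bibitem{Luk} J. Luk, \emph{Stability of vacuum for the Landau equation with moderately soft potentials}, arXiv:1807.07551.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022), 567--778 and 779--889.

\bibitem{Nus} R. D. Nussbaum, \emph{The radius of the essential spectrum}, Duke Math. J. 37 (1970), 473--478.

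\bibitem{SWWZ} F. Shao, S. Wang, D. Wei, Z. Zhang, \emph{Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases}, arXiv:2501.15701.

\bibitem{Sne} S. Snelson, \emph{Gaussian bounds for the inhomogeneous Landau equation with hard potentials}, SIAM J. Math. Anal. 52 (2020), 2081--2097.

\bibitem{ST} S. Snelson, S. A. Taylor, \emph{Existence of smooth solutions to the Landau equation with hard potentials and irregular initial data}, arXiv:2407.10293.

\bibitem{SV} D. W. Stroock, S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.

\end{thebibliography}

\end{document}
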